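\documentclass[a4paper,12pt]{article}

\usepackage{amsfonts,amsmath,amsopn,amsthm}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}

\theoremstyle{remark}
\newtheorem{massumption}[lemma]{Main assumption}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\size}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\rmax}{\widetilde{\max}}
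\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spr}{sp}

\title{$L^2$ harmonic forms on wild Hitchin moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the $L^2$ harmonic forms of the complete hyperK{\"a}hler
metrics on moduli spaces of meromorphic connections on a curve: they
form exactly the image of the compactly supported cohomology in the
ordinary cohomology.

The genus, the rank, the orders of the poles and the semisimple residues
are arbitrary, and the leading coefficient at each irregular pole is
regular. The proof uses no asymptotic model for the metric, but only the
growth of a K{\"a}hler potential on the wild character variety.
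\end{abstract}

\section*{Introduction}

On a compact Riemann surface, consider the solutions of Hitchin's
equations whose flat connection has prescribed parabolic weights and
prescribed polar parts
\begin{equation}\label{int-D}
d+A_{k+1}\frac{dz}{z^{k+1}}+\cdots+A_1\frac{dz}{z},
\end{equation}
the $A_j$ being diagonal matrices. Biquard and Boalch \cite{BB04} proved
that they form a hyperK{\"a}hler manifold $\cM$, which is complete when
there is no reducible solution.

On a complete manifold, the natural map from compactly supported to
ordinary cohomology factors through the space $\cH^*$ of $L^2$ harmonic
forms,
\begin{equation}\label{int-H}
H^*_c\longrightarrow \cH^*\longrightarrow H^*,
\end{equation}
so that its image is a lower bound for $\cH^*$. The $S$-duality
conjectures of Sen \cite{Sen94} and Vafa and Witten \cite{VW94} predict
that this bound is attained on moduli spaces of monopoles and
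instantons, and in 1995 Hitchin asked what happens on moduli spaces of
Higgs bundles, see \cite{Hau10}. There is no general reason for
equality: the Taub-NUT metric on $\bR^4$ has a nonzero $L^2$ harmonic
form.

In this article we answer the question in the meromorphic case, under
the assumption that at each pole
\begin{equation}\label{reg}
A_{k+1}\textrm{ has distinct eigenvalues if }k\geq 1.
\end{equation}
There is no such restriction at the simple poles.

\begin{theorem}\label{th:main}
Suppose that (\ref{reg}) holds and that $\cM$ has no reducible point.
Then the map $\cH^*(\cM)\to H^*(\cM)$ is injective, and induces an
isomorphism
$$ \cH^*(\cM)\cong \im\big(H^*_c(\cM)\to H^*(\cM)\big). $$
The same holds for the moduli space of solutions with fixed determinant.
\end{theorem}

The fixed determinant case is the interesting one in positive genus,
where $\cM$ has a flat factor up to a finite cover.

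\begin{corollary}\label{c:main}
On these spaces, all $L^2$ harmonic forms have middle degree, and are
primitive of type $(q,q)$ for each of the complex structures, where $4q$
is the real dimension. Their number is the rank of the intersection
form. It does not change when one deforms the curve, the positions of
the poles and the matrices $A_2,\dots,A_{k+1}$, subject to (\ref{reg}),
and the monodromy of such a deformation acts on $\cH^*$ through a finite
group.
\end{corollary}

Hitchin \cite{Hit00} proved the vanishing outside the middle degree for
the moduli spaces without poles, by writing a K{\"a}hler form as the
differential of a form of linear growth, following Gromov \cite{Gro91}
and Jost and Zuo \cite{JZ00}. For the spaces considered here, even this
part of the statement does not follow from his argument: in general
there is no circle action, the Higgs field is not in $L^2$, and none of
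the K{\"a}hler forms is exact.

The middle degree has been computed in situations where the geometry at
infinity is precisely known: by Hausel, Hunsicker and Mazzeo
\cite{HHM04} for fibred boundary metrics, which include the ALG spaces
of real dimension four, and by Carron \cite{Car11}, Kottke and Rochon
\cite{KR21}, and Dimakis and Rochon \cite{DR24} for Hilbert schemes,
monopoles of charge three and quiver varieties. No such description is
available for $\cM$ in general.

Hitchin's original spaces correspond to a single marked point with a
scalar model. In rank two and with fixed determinant the image of
$H_c^*$ is then zero \cite{Hau98}, and theorem \ref{th:main} contains
the vanishing conjectured there. The main difficulty in what follows,
however, comes from the irregular poles.

Our method is to regard $\cM$ as an affine variety, namely a wild
character variety, and to apply the following criterion. We write
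$d^c=i(\bar\partial-\partial)$.

\begin{theorem}\label{th:crit}
Let $M\subset\bC^m$ be a smooth connected closed algebraic subvariety,
and let $\ell(x)=\log(3+|x|^2)$. Let $\omega=\eta+dd^cu$ be a complete
K{\"a}hler metric on $M$, where the form $\eta$ extends smoothly to some
smooth projective compactification. Denote by $B(R)$ the closed geodesic
balls around a fixed point. Suppose that there are a constant $c$ and,
for all large $R$, a continuous plurisubharmonic function $V_R$ on $M$,
such that
\begin{enumerate}
\item[(i)] $V_R\leq R$ and $u\geq -cR^2$ on $B(R)$;
\item[(ii)] $u\leq cR^2$ on $\{V_R\leq 2R\}$;
\item[(iii)] $\dfrac{\ell}{c\sqrt{\log R}}-c\leq V_R\leq c\sqrt{\log R}\;\ell$.
\end{enumerate}
Then $\cH^*(M)\to H^*(M)$ is injective, with the same image as
$H_c^*(M)$.
\end{theorem}

To prove it, we close up the ball $B(R)$ inside a fixed projective
manifold, and show that the resulting compact K{\"a}hler metric has no
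nonzero eigenvalue below a multiple of $1/(R^2\log R)$. An $L^2$
harmonic form then gives rise to a cohomology class of the compact
manifold. The freedom to vary the K{\"a}hler class outside the ball
forces this class to vanish on the divisor at infinity.

The logarithms come from the irregular poles. A solution at distance $R$
in $\cM$ becomes abelian only for $|z|\lesssim R^{-1/k}$, and this disk
is separated from the rest of the curve by a cylinder of length about
$\log R$. The estimates have to be sharp, since the argument uses the
divergence of $\sum 1/j$ and would fail with $(\log R)^{1+\epsilon}$ in
place of $\log R$ in the eigenvalue bound. If the leading coefficient
has repeated eigenvalues there are several nested cylinders, and we do
not treat this case.

In sections \ref{s_model} and \ref{s_stokes} we describe $\cM$ in terms
of Stokes data and define the functions $V_R$. The potential is
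constructed in section \ref{s_potential}. The hypotheses of theorem
\ref{th:crit} are checked in sections \ref{s_disk} and \ref{s_test},
which completes the proof of theorem \ref{th:main}. The eigenvalue
estimate is the subject of section \ref{s_eigen}, and the criterion is
proven in section \ref{s_proof}.

Cohomology has real coefficients. The letter $c$ denotes positive
constants independent of $R$, which may change from line to line, and we
put $L=\log R$.

\section{Local model}\label{s_model}

Fix a compact Riemann surface $X$, a rank $n$, and a nonempty finite set
of marked points. Near each marked point $p$, choose a coordinate
$z=re^{i\vartheta}$, the disks $\{r\leq2\}$ being disjoint. Choose also
an integer $k\geq0$ and diagonal matrices
$$ Q=\frac{Q_k}{z^k}+\cdots+\frac{Q_1}{z},\qquad \lambda,\qquad \alpha, $$
where $\alpha$ has entries in $[0,1[$. In a unitary frame, the model of
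\cite[\S1]{BB04} is
\begin{equation}\label{model}
D_0=d+i\alpha\,d\vartheta+\phi_0,\qquad \phi_0=\theta_0+\theta_0^*,\qquad
\theta_0=\frac12dQ+\lambda\frac{dz}{z}.
\end{equation}
It has the diagonal horizontal frame
\begin{equation}\label{frame}
F=\exp(-\re Q+\gamma\log r-i\mu\vartheta),\qquad
\gamma=-2\re\lambda,\quad \mu=\alpha+2i\im\lambda .
\end{equation}
In the notation (\ref{int-D}), $dQ$ is the irregular part, and $A_1$ is
equal to $\mu$ modulo integers.

Extend $D_0$ to a connection on a hermitian bundle $E$ over the
punctured curve. Write any connection as $A=A^++\phi$, with $A^+$
unitary and $\phi=\theta+\theta^*$ selfadjoint. We shall use the
following results of \cite[\S\S2--8]{BB04}.
\begin{enumerate}
\item There is an affine space $\cA$ of connections $D_0+a$, where $a$
lies in a weighted Sobolev space contained in $L^2$. It is acted on by
unitary and complex gauge groups $\cG\subset\cG_\bC$. Their elements are
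continuous at $p$, with value in the centralizer $H_p\subset GL_n(\bC)$
of $(Q,\lambda,\alpha)$.
\item The space $\cM$ is the quotient by $\cG$ of the set of flat
connections in $\cA$ such that $d_{A^+}^*\phi=0$. If it has no reducible
point, it is a complete hyperK{\"a}hler manifold. Its tangent space
consists of the $L^2$ harmonic 1-forms with values in $\End E$, with the
$L^2$ metric. For the complex structure $a\mapsto ia$, it is the
K{\"a}hler quotient of the space of flat connections, the moment map
being given by $d_{A^+}^*\phi$.
\item The space $\cM$ is in bijection with the $\cG_\bC$-orbits of
stable flat connections in $\cA$, and with the stable parabolic
meromorphic connections having the polar parts of the model. The degree
of a subconnection is the sum of the weights $\gamma_i$ which it
carries. The Higgs field $\theta$ of a solution is meromorphic, with
polar part $\theta_0$ in a suitable holomorphic frame.
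\end{enumerate}
From now on $\cM$ has the complex structure $a\mapsto ia$, and $\omega$
is the corresponding K{\"a}hler form.

\begin{massumption}\label{ass}
The matrix $Q_k$ has distinct eigenvalues whenever $k\geq1$. The space
$\cM$ is nonempty and has no reducible point.
\end{massumption}

The map $(A^+,\theta)\mapsto(A^+,e^{i\tau}\theta)$ is an isometry from
$\cM$ to the moduli space with data
$(e^{i\tau}Q,e^{i\tau}\lambda,\alpha)$, and preserves the condition of
having fixed determinant. Choosing $\tau$ generic, we can therefore
suppose that
\begin{equation}\label{generic}
\im\sum\varepsilon_{p,i}\lambda_{p,i}=0\ \Longrightarrow\
\sum\varepsilon_{p,i}\lambda_{p,i}=0
\qquad\textrm{for all }\varepsilon_{p,i}\in\{0,\pm1\}.
\end{equation}
In particular, at a simple pole, equal eigenvalues of the monodromy
$e^{-2\pi i\mu}$ carry equal weights, and $H_p$ is the centralizer of
this monodromy. At an irregular pole $H_p$ is the diagonal torus.

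\section{Stokes data}\label{s_stokes}

We recall the description of flat connections by Stokes data
\cite{Boa01,Boa14}. Let $\cA^\infty\subset\cA$ be the space of
connections $D_0+a$, with $a$ smooth on $X$ and vanishing to infinite
order at the marked points. Let $\cG^\infty\subset\cG_\bC$ be the group
of smooth gauge transformations which agree to infinite order at $p$
with a constant in $H_p$. These are the spaces of \cite[\S4]{Boa01},
written in the unitary frame. The change of frame is diagonal and has
polynomial growth, together with its inverse and its derivatives, so it
preserves vanishing to infinite order.

Suppose $k\geq1$, and let $q_1,\dots,q_n$ be the entries of $Q$. A
direction $d$ is singular if, for some pair $i\neq j$, the leading term
of $q_i-q_j$ is real and positive along $d$. The Stokes group of $d$
consists of the unipotent matrices $e^N$, where $N_{ij}=0$ unless
$(i,j)$ is such a pair. For such $N$, for $\vartheta$ close to $d$ and
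$r$ small, one has
\begin{equation}\label{decay}
|FNF^{-1}|\leq |N|\,e^{-\epsilon r^{-k}},
\end{equation}
with a fixed $\epsilon>0$.

After rotating the coordinate, the singular directions are
$0<d_1<\dots<d_\nu<2\pi$; extend the numbering periodically. A flat
connection in $\cA^\infty$ has canonical horizontal frames
$F_0,\dots,F_\nu$ on the universal cover of the punctured disk, with
\begin{equation}\label{canon}
F_lF^{-1}\longrightarrow 1\quad\textrm{as }r\to0,\qquad
d_l-\frac{\pi}{2k}<\vartheta<d_{l+1}+\frac{\pi}{2k}.
\end{equation}
The Stokes matrix $S_l=F_{l-1}^{-1}F_l$ belongs to the Stokes group of
$d_l$, and the monodromy in the frame $F_0$ is
$e^{-2\pi i\mu}(S_1\cdots S_\nu)^{-1}$. At a simple pole there is a
single frame $F_0$, and there are no Stokes matrices.

Conversely, given Stokes matrices $S_l=e^{N_l}$, let $\chi_l(\vartheta)$
increase from $0$ to $1$ in a small interval around $d_l$. Then
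\begin{equation}\label{explicit}
D=D_0+\sum_l d\chi_l\; FN_lF^{-1}
\end{equation}
is a flat connection on the disk with these Stokes matrices. Indeed,
near $d_l$ it has the horizontal frame
$F_0=Fe^{-\chi_lN_l}S_{l-1}^{-1}\cdots S_1^{-1}$.

Fix a base point of $X$, a basis of the fibre there, and paths to the
marked points. A flat connection in $\cA^\infty$ then determines
\begin{itemize}
\item the monodromies $U_1,\dots,U_{2g}$ along the handles, and $T_p$
around the marked points;
\item the matrices $C_p$ expressing the frames $F_0$ in the transported
basis;
\item the Stokes matrices $S_{p,l}$.
\end{itemize}
These tuples, subject to the relation of the surface group and to the
formula for the local monodromies, form an affine variety $\tM$. The
group $\bG=(GL_n(\bC)\times\prod H_p)/\bC^*$ acts on it by changing the
frames. The points of $\tM$ classify the flat connections in
$\cA^\infty$ with a basis at the base point, up to the elements of
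$\cG^\infty$ equal to $1$ at the marked points. Every point of $\tM$ has
a neighbourhood which is represented by a holomorphic family of such
connections: use (\ref{explicit}) on the disks, and holomorphically
varying transition functions elsewhere.

\begin{lemma}\label{l_affine}
The quotient map $\tM\to M=\tM/\bG$ is a principal bundle over a smooth
affine variety, and $M$ is biholomorphic to $\cM$.
\end{lemma}
\begin{proof}
Suppose that a meromorphic connection with the given formal data is
reducible. Take one of its Jordan-H{\"o}lder factors. The relation
between the determinants of its monodromies shows that the sum of the
exponents $\mu_{p,i}$ which it carries is an integer. By
(\ref{generic}), the sum of the corresponding $\gamma_{p,i}$ is zero.
Each factor is therefore stable of degree zero, and comes from a
solution of Hitchin's equations. The direct sum of these solutions is a
reducible point of $\cM$, contrary to assumption \ref{ass}.

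So all these connections are irreducible, and hence stable. By
\cite[\S9]{Boa14}, $\bG$ acts freely on $\tM$ with closed orbits and the
quotient is smooth. The correspondence of section \ref{s_model} and the
classification by Stokes data give a bijection $M\to\cM$. It is
holomorphic because it comes from holomorphic families in $\cA$.
\end{proof}

Fix a closed embedding $M\subset\bC^m$, and define $\ell$ as in theorem
\ref{th:crit}. For an invertible matrix $g$ put
$$
\size{g}=\log\max(|g|,|g^{-1}|),\qquad
\spr(g)=\max\big\{\big|\log|\zeta|\big|,\ \zeta\textrm{ eigenvalue of }g\big\},
$$
where $|g|$ is the operator norm. Both functions are continuous and
plurisubharmonic, and $\spr(g)\leq\size{g}$. Let $\Psi$ be the maximum
of $\size{g}$ over all the matrices $g$ of a tuple in $\tM$. We shall
need a weighted version of $\Psi$: let $\Psi_R$ be the maximum of the
following quantities.
\begin{equation}\label{PsiR}
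\begin{array}{ll}
\size{U_j},\quad \size{T_p},\quad \size{S_{p,l}}, & \\[1mm]
\size{C_p} & \textrm{for the simple poles }p,\\[1mm]
\size{C_p}/\sqrt{L},\quad \sqrt{L}\,\spr(T_p) & \textrm{for the irregular poles }p.
\end{array}
\end{equation}
Let $W_R$ be the function on $M$ obtained by minimizing $\Psi_R$ on the
fibres. The function $V_R$ will be a constant multiple of $W_R$.

\begin{lemma}\label{l_W}
The function $W_R$ is continuous and plurisubharmonic, and
$$ \frac{\ell}{c\sqrt L}-c\leq W_R\leq c\sqrt L\;\ell . $$
\end{lemma}
\begin{proof}
The function $\Psi_R$ is a continuous exhaustion of $\tM$, so $W_R$ is
continuous. It is also plurisubharmonic and invariant under the maximal
compact subgroup of $\bG$. By the minimum principle of Kiselman and Loeb
\cite{Kis78,Loe85}, the infimum along the fibres of such a function on a
principal bundle with reductive group is plurisubharmonic.

Next, $\Psi/\sqrt L\leq\Psi_R\leq\sqrt L\,\Psi$. The coordinates on $M$
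are polynomials in the matrices and their inverses, hence
$\ell\leq c(1+\Psi)$. Finally, the minimum of $e^\Psi$ along the fibres
is a continuous semialgebraic function on the closed set
$M\subset\bC^m$. It therefore has polynomial growth, which means that
$\min\Psi\leq c\,\ell$.
\end{proof}

\section{The K{\"a}hler potential}\label{s_potential}

On $\cA^\infty$, the regularized energy
$$ \cE(D)=\frac12\int_X\big(|\phi|^2-|\phi_0|^2\big) $$
converges absolutely. (A similar regularization is used in \cite{FN17}.)
It is the sum of $\frac12\|\phi-\phi_0\|^2$ and of a real linear
function, so $dd^c\cE$ is the flat K{\"a}hler form $\omega_\cA$.

The harmonic metrics do not in general keep the connection inside
$\cA^\infty$. For this reason we also use the Donaldson functional
$\cD(A,g)$, defined for $A\in\cA$ and $g\in\cG_\bC$. This is the
Kempf-Ness function of the moment map. It vanishes for $g$ unitary,
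satisfies $\cD(A,g'g)=\cD(gA,g')+\cD(A,g)$, and for $\xi$ selfadjoint
$$ \frac{d}{dt}\Big|_{t=0}\cD(A,e^{t\xi})=-\int_X\langle d_{A^+}^*\phi,\xi\rangle . $$
It is convex along $e^{t\xi}$. Therefore, if $A$ is flat and stable,
$\cD(A,\cdot)$ reaches its minimum when $gA$ is a solution of Hitchin's
equations. For $D\in\cA^\infty$ flat, we define
\begin{equation}\label{def_u}
\tu(D)=\cE(D)+\min_{g\in\cG_\bC}\cD(D,g)\ \leq\ \cE(D).
\end{equation}

\begin{lemma}\label{l_pot}
The function $\tu$ descends to a smooth function on $\tM$, and $dd^c\tu$
is the pullback of $\omega$. There is a real linear combination $\chi$
of logarithms of moduli of algebraic characters of $\bG$, such that
$\tu(gx)=\tu(x)+\chi(g)$.
\end{lemma}
\begin{proof}
Let $\xi$ be selfadjoint in the Lie algebra of $\cG^\infty$. Under
$e^{t\xi}$, the variation of $\phi$ is $-d_{A^+}\xi$. Integrate by
parts, using $\phi_0(\partial_r)=\partial_r\re Q-\gamma/r$ and the fact
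that $\re Q$ has mean zero on circles:
$$ \frac{d}{dt}\Big|_{t=0}\cE(e^{t\xi}D)
=-\int_X\langle d_{A^+}^*\phi,\xi\rangle-2\pi\sum_p\tr\big(\gamma\,\xi(p)\big). $$
By the polar decomposition, it follows that for $g\in\cG^\infty$
$$ \cE(gD)=\cE(D)+\cD(D,g)-2\pi\sum_{p,b}\gamma_{p,b}\log|\det g(p)_b|, $$
where $b$ runs over the blocks of $H_p$. By the cocycle relation,
$\tu(gD)-\tu(D)$ is equal to the last term of this formula. Hence $\tu$
descends to $\tM$, and transforms as stated.

The formula for $dd^c\tu$ is the usual one for a K{\"a}hler quotient,
see \cite{BG97}. Let us recall the argument. For holomorphic families
$A(x)\in\cA$ and $g(x)\in\cG_\bC$, the moment map identity gives
$$ (gA)^*\omega_\cA=A^*\omega_\cA+dd^c\cD(A,g). $$
Represent a neighbourhood of $x_0\in\tM$ by a holomorphic family
$D(x)\in\cA^\infty$. Choose $g(x)$ holomorphic so that $A(x)=g(x)D(x)$
is a solution at $x_0$, and so that its first derivatives at $x_0$ are
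harmonic. Then the moment map of $A(x)$ is $O(|x-x_0|^2)$. By the
implicit function theorem, $\min\cD(A(x),\cdot)$ is smooth in $x$ and is
$O(|x-x_0|^4)$. Therefore
$$ \tu=\cE(D)+\cD(D,g)+O(|x-x_0|^4), $$
and at $x_0$ we get $dd^c\tu=A^*\omega_\cA$, which is the $L^2$
K{\"a}hler form.
\end{proof}

\begin{lemma}\label{l_upm}
One can write $\omega=\eta_\pm+dd^cu_\pm$ on $M$, where
$\eta_-\leq0\leq\eta_+$, both forms extend smoothly to a smooth
projective compactification, and on $\tM$
$$ |u_\pm-\tu|\leq c(1+\Psi). $$
\end{lemma}
\begin{proof}
Write $\chi=\sum_l c_l\log|\chi_l|^2$, with algebraic characters
$\chi_l$ and coefficients $c_l\geq0$. Since $M$ is affine, for each $l$
there are finitely many regular functions $f_{l,j}$ on $\tM$, without
common zero, such that $f_{l,j}(gx)=\chi_l(g)f_{l,j}(x)$. Put
$$ f_+=\sum_lc_l\log\sum_j|f_{l,j}|^2. $$
By the Nullstellensatz, $|f_+|\leq c(1+\Psi)$. The function
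$u_+=\tu-f_+$ is invariant. The form $\eta_+=dd^cf_+$ is a nonnegative
combination of pullbacks of Fubini-Study forms by morphisms from $M$ to
projective spaces, and these morphisms extend to a suitable
compactification. The same construction applied to $-\chi$ gives a
function $f_-$, and we take $u_-=\tu+f_-$ and $\eta_-=-dd^cf_-$.
\end{proof}

\section{Analysis on the disk}\label{s_disk}

We now bound the Stokes data of the points of a geodesic ball $B(R)$ of
$\cM$, with fixed centre. We need the following form of Simpson's main
estimate, due to Mochizuki \cite[\S2.1]{Moc16}.

\begin{lemma}[Mochizuki]\label{l_moc}
Consider a solution of rank $n$ of Hitchin's equations on the unit disk,
with Higgs field $f\,dz$. Suppose that the eigenvalues of $f$ are
holomorphic functions $f_i$, and that there are constants $b_i$ with
$$ \delta=\min_{i\neq j}|b_i-b_j|\geq1,\qquad |b_i|\leq c_0\delta,\qquad
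|f_i-b_i|\leq\delta/100. $$
Then, on the disk of radius $1/2$, unit vectors in distinct eigenlines
have scalar product at most $ce^{-\epsilon\delta}$, where $c$ and
$\epsilon>0$ depend only on $n$ and $c_0$.
\end{lemma}

\begin{lemma}\label{l_ball}
For $R$ large, one has $W_R\leq cR$ on $B(R)$.
\end{lemma}
\begin{proof}
Join a point of $B(R)$ to the centre by a path of length at most $R$,
and lift the path horizontally to $\cA$. The point is then represented
by a solution $A=D_0+a$ with $\|a\|_{L^2}\leq cR$. We shall use two
standard facts. First, in unitary frames, the parallel transport $g$
along a path satisfies $\size{g}\leq c\int|\phi|$. Second, if
$\theta=f\,dz$ in a local coordinate, then $|f|^2$ is subharmonic, by
the Bochner formula. So the $L^2$ norm of $\phi$ controls its supremum
on smaller sets.

Choose an orthonormal basis at the base point. On a fixed compact subset
of the punctured curve we have $|\phi|\leq cR$, and therefore
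$$ \size{U_j}\leq cR,\qquad \size{T_p}\leq cR. $$
If $p$ is a simple pole, then $T_p$ is diagonalizable with fixed
eigenvalues, so its spectral projectors are fixed polynomials in $T_p$.
Using the action of $H_p$, choose orthonormal bases of the eigenspaces.
This gives $\size{C_p}\leq cR$.

Now let $p$ be an irregular pole. Put $\varrho=\epsilon_0R^{-1/k}$,
where the constant $\epsilon_0$ will be fixed below. Let $R_j$ be the
$L^2$ norm of $\phi$ on the annulus $2^{-j-2}\leq r\leq2^{-j+1}$. Then
\begin{equation}\label{dyadic}
r|\phi|\leq cR_j\quad\textrm{for }2^{-j-1}\leq r\leq2^{-j}.
\end{equation}
The square of the $L^2$ norm of $\phi_0$ on $\{\varrho/4\leq r\leq2\}$
is $O(\varrho^{-2k})=O(R^2)$. Hence $\sum R_j^2\leq cR^2$, the sum being
over the indices $j\geq0$ with $2^{-j}\geq\varrho$. The number of these
indices is comparable to $L$, and we deduce
\begin{equation}\label{neck}
\min_jR_j\leq \frac{cR}{\sqrt L},\qquad \sum_jR_j\leq cR\sqrt L .
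\end{equation}
As $T_p$ is conjugate to the transport around any circle, the first
inequality gives $\spr(T_p)\leq cR/\sqrt L$. It remains to understand
the disk $r\leq\varrho$.

\begin{claim}
If $\epsilon_0$ is small enough, then for $r\leq\varrho$ the eigenvalues
of $\phi(\partial_r)$ differ from those of $\phi_0(\partial_r)$ by at
most $cR/\varrho$.
\end{claim}

The characteristic polynomial of $z^{k+1}\theta/dz$ is holomorphic on
the whole disk. By (\ref{dyadic}), its coefficients are bounded on the
circle $r=R^{-1/k}$, by a constant which does not depend on
$\epsilon_0$. So they are bounded inside this circle. At $z=0$ the roots
are the eigenvalues of $-kQ_k/2$, which are distinct. By the Schwarz
lemma we can fix $\epsilon_0$ so that, for $r\leq2\varrho$, the roots
are holomorphic functions which remain as close as we wish to their
values at $0$.

Because the polar part of $\theta$ is $\theta_0$, the eigenvalues of
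$\theta$ have the form $\theta_{0,i}+h_i\,dz$ with $h_i$ holomorphic. On
the circle $r=\varrho$ we have $|h_i|\leq cR/\varrho$, and by the
maximum principle the same holds inside.

Now apply lemma \ref{l_moc} on a disk centred at $z$, whose radius is a
small fixed multiple of $|z|$. After rescaling, $\delta$ is comparable
to $r^{-k}$. It follows that $\theta/dz$ differs from a normal
endomorphism with the same eigenvalues by
$O(r^{-k-1}e^{-\epsilon r^{-k}})=O(1)$. Since
$\phi(\partial_r)=\theta(\partial_r)+\theta(\partial_r)^*$, the claim
follows.

\medskip
Write $A=gD$, with $D\in\cA^\infty$ and $g\in\cG_\bC$. Changing $D$ by
an element of $\cG^\infty$, we can suppose $g(p)=1$. Then $A$ has
horizontal frames $F_l$ satisfying (\ref{canon}).

Fix $l$. The sector in (\ref{canon}) has opening larger than $\pi/k$. It
thus contains two directions $\vartheta$ and $\vartheta+\pi/k$, along
which the leading terms of the $\re q_i$ are distinct. Number the
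columns $y_1,\dots,y_n$ of $F_l$, and the entries $F^1,\dots,F^n$ of
$F$, so that along the direction $\vartheta$ the entry $F^1$ decays
fastest as $r\to0$, then $F^2$, and so on. For small $r$, the numbers
$\partial_r\log|F^i|$ are then the eigenvalues of $-\phi_0(\partial_r)$
in decreasing order.

The section $v=y_1\wedge\dots\wedge y_j$ is horizontal. Therefore
$\partial_r\log|v|$ is at most the sum of the $j$ largest eigenvalues of
$-\phi(\partial_r)$, and by the claim
$$ \partial_r\log\frac{|v|}{|F^1\cdots F^j|}\leq \frac{cR}{\varrho}. $$
The quotient tends to $1$ as $r\to0$, and $\size{F}\leq cR$ for
$r=\varrho$. Hence $|v|\leq e^{cR}$ at the point $\varrho e^{i\vartheta}$.
For $j=n$ the inequality holds in both directions, and we also get
$|v|\geq e^{-cR}$. Along the direction $\vartheta+\pi/k$ the order is
reversed, and the same argument bounds $y_j\wedge\dots\wedge y_n$. By
(\ref{dyadic}), moving along the circle $r=\varrho$ changes these bounds
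by a factor at most $e^{cR}$. So at $z=\varrho$ we have, for all $j$,
$$ |y_1\wedge\dots\wedge y_j|\leq e^{cR},\qquad
|y_j\wedge\dots\wedge y_n|\leq e^{cR},\qquad
|y_1\wedge\dots\wedge y_n|\geq e^{-cR}. $$
The natural map $\Lambda^jE\otimes\Lambda^{n-j+1}E\to E\otimes\Lambda^nE$
sends the product of the first two multivectors to
$\pm y_j\otimes(y_1\wedge\dots\wedge y_n)$. Therefore $|y_j|\leq e^{cR}$.
Using the lower bound on the determinant once more, we find that in a
unitary frame at $z=\varrho$
$$ \size{F_l}\leq cR . $$
This gives $\size{S_{p,l}}\leq cR$. Finally, transport $F_0$ from
$z=\varrho$ to the base point. By (\ref{dyadic}) and (\ref{neck}) we
obtain $\size{C_p}\leq cR\sqrt L$. All the quantities (\ref{PsiR}) are
thus bounded by $cR$.
\end{proof}

\section{Test metrics}\label{s_test}

In the other direction, we bound the potential in terms of the Stokes
data.

\begin{lemma}\label{l_test}
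For every $c_0$ there is a constant $c$ such that, for $R$ large,
$\Psi_R(x)\leq c_0R$ implies $\tu(x)\leq cR^2$.
\end{lemma}
\begin{proof}
By (\ref{def_u}), it is enough to represent $x$ by one connection
$D\in\cA^\infty$ with $\cE(D)\leq cR^2$. We construct a hermitian metric
on the flat bundle defined by $x$, with unitary frames near the poles in
which the connection is (\ref{explicit}). The resulting hermitian bundle
is isomorphic to $E$, compatibly with these frames, because its relative
degree is determined by the exponents $\mu$. It suffices to construct a
Lipschitz metric, since it can be smoothed with an arbitrarily small
change of energy.

Let $P$ be the symmetric space of hermitian metrics on the fibre over
the base point. A metric on the flat bundle is an equivariant map to
$P$, and $|\phi|$ is a fixed multiple of the norm of its differential.
The distance from $h\in P$ to $gh$ is comparable to $\size{g}$, computed
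in an $h$-orthonormal basis. Since $P$ has nonpositive curvature, the
distance is convex, and we have two constructions on cylinders. Recall
that the energy is conformally invariant.
\begin{enumerate}
\item[(a)] Take two equivariant maps over a circle, which are
$cR$-Lipschitz and at distance at most $cR$ from each other. The
geodesic homotopy between them, over a cylinder of length $1$, has
energy $O(R^2)$.
\item[(b)] Take a path $h(t)$ in $P$. Sending $\{t\}\times[0,2\pi]$ to
the geodesic from $h(t)$ to $T_ph(t)$ defines an equivariant map over a
cylinder, with energy at most
$$ c\int\big(|h'(t)|^2+\dist(h(t),T_ph(t))^2\big)\,dt. $$
\end{enumerate}

Let $h_0\in P$ be the metric for which the basis at the base point is
orthonormal. Triangulate the complement of the disks $\{r<1\}$. Send a
lift of each vertex to $h_0$, extend equivariantly, and fill in the
edges and the triangles by geodesics. Since $\size{U_j}$ and
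$\size{T_p}$ are $O(R)$, this map is $cR$-Lipschitz, and its energy is
$O(R^2)$.

At a simple pole, take the model metric on the disk $r\leq e^{-1}$.
Because $\size{C_p}\leq c_0R$, we can join it to the previous map by
(a).

At an irregular pole, put $\varrho=\epsilon_1R^{-1/k}$, and take the
connection (\ref{explicit}) on the disk $r\leq\varrho$. We have
$|N_l|\leq e^{cR}$. If $\epsilon_1$ is a small enough constant, then by
(\ref{decay}) the difference $D-D_0$ is $O(e^{-\epsilon r^{-k}/2})$ on
this disk, whose contribution to $\cE$ is therefore bounded. Let
$h_1\in P$ be the metric for which $F_0$ is orthonormal. Over the circle
$r=\varrho$, our map to $P$ is $cR$-Lipschitz and stays at distance
$O(R)$ from $h_1$. The bounds on $T_p$, $S_{p,l}$ and $C_p$ give
$$ \dist(h_0,T_ph_0)\leq cR,\qquad \dist(h_1,T_ph_1)\leq cR,\qquad
\dist(h_0,h_1)\leq cR\sqrt L. $$
For $j=0,1$, put $T_p$ in triangular form in an $h_j$-orthonormal basis.
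Rescaling the basis vectors by successive powers of $e^{cR}$ makes the
off-diagonal entries as small as we wish. Since
$\spr(T_p)\leq c_0R/\sqrt L$, we obtain metrics $h'_j$ with
$$ \dist(h_j,h'_j)\leq cR,\qquad \dist(h'_j,T_ph'_j)\leq cR/\sqrt L. $$

The cylinder $\varrho\leq r\leq1$ has length comparable to $L$. On its
two end pieces of length $1$, use (a). In between, use (b), for the path
which goes from $h_0$ to $h_0'$ in time $1$, then to $h'_1$, and then to
$h_1$ in time $1$, along geodesics. By convexity,
$\dist(h,T_ph)\leq cR/\sqrt L$ on the middle geodesic, which has length
$O(R\sqrt L)$. The energy of the cylinder is at most
$$ c\Big(R^2+L\cdot\frac{R^2}{L}+\frac{R^2L}{L}\Big)\leq cR^2. $$
The term $-|\phi_0|^2$ only decreases $\cE$, so the lemma follows.
\end{proof}

At a point of $\tM$ where $\Psi_R\leq c_0R$, we have
$\Psi\leq c_0R\sqrt L$. By lemma \ref{l_upm}, it follows that on the set
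$\{W_R\leq c_0R\}$
\begin{equation}\label{upper}
u_\pm\leq cR^2,\qquad |u_+-u_-|\leq cR\sqrt L.
\end{equation}

\begin{lemma}\label{l_lower}
One has $u_+\geq-cR^2$ on $B(R)$.
\end{lemma}
\begin{proof}
By lemma \ref{l_ball} and (\ref{upper}), we can choose $c$ so that the
functions $w_\pm=cR^2-u_\pm$ are nonnegative on $B(4R)$. The signs of
$\eta_\pm$ show that $w_-$ is superharmonic, and that
$\operatorname{div}\nabla w_+$ is bounded below by a constant.

The manifold $\cM$ is complete and Ricci flat. So the weak Harnack
inequality holds with constants independent of $R$ \cite[\S5]{SC92}: for
some $s>0$, the $L^s$ average of $w_-$ on $B(2R)$ is at most a constant
times its value at the centre. This average is therefore $O(R^2)$. By
(\ref{upper}), the same is true for $w_+$.

Finally, $w_++ct^2$ is subharmonic on $B(4R)\times\bR$ for a suitable
constant $c$. The mean value inequality \cite{LS84} bounds its supremum
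on a ball of radius $R$ by its $L^s$ average on the ball of radius $2R$.
Hence $w_+\leq cR^2$ on $B(R)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{th:main}]
Work on a connected component of $M$. Take $u=u_+$, $\eta=\eta_+$ and
$V_R=W_R/c$, where $c$ is the constant of lemma \ref{l_ball}. In theorem
\ref{th:crit}, hypothesis (i) follows from lemmas \ref{l_ball} and
\ref{l_lower}, hypothesis (ii) from (\ref{upper}), and hypothesis (iii)
from lemma \ref{l_W}.

These hypotheses pass to any smooth connected closed algebraic
subvariety of $M$, with the induced metric, because its balls are
contained in the balls of $M$ with the same centre. In particular they
hold on the components of the moduli space with fixed determinant.
\end{proof}

\begin{proof}[Proof of corollary \ref{c:main}]
An affine manifold of real dimension $4q$ has no cohomology in degrees
above $2q$, and no compactly supported cohomology in degrees below $2q$.
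So $\cH^*=\cH^{2q}$, and its dimension is the rank of the intersection
form.

The three Lefschetz operators and their adjoints preserve $\cH^*$, and
therefore vanish on it. As in \cite{Hit00}, it follows that the harmonic
forms are primitive of type $(q,q)$ for each complex structure, and
satisfy $*\psi=(-1)^q\psi$. The image of $H_c^{2q}(\cM,\bZ)$ is thus a
lattice in $\cH^{2q}$ with a definite intersection form, and its group
of isometries is finite. Finally, in the deformations considered, the
varieties $M$ form a locally trivial family \cite[\S10]{Boa14}.
\end{proof}

\section{Small eigenvalues}\label{s_eigen}

For a K{\"a}hler metric $\omega$ on a compact manifold, let
$\lambda_1(\omega)$ be the smallest nonzero eigenvalue of the Hodge
Laplacian, acting on forms of all degrees.

\begin{lemma}\label{l_eigen}
Let $\omega$ and $\omega+dd^c\varphi$ be K{\"a}hler metrics on a compact
manifold. Then
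$$ \Big|\frac1{\lambda_1(\omega+dd^c\varphi)}-\frac1{\lambda_1(\omega)}\Big|
\leq c\,\sup|\varphi|, $$
where $c$ depends only on the dimension.
\end{lemma}

The idea of estimating a Lefschetz operator by means of a potential goes
back to Donnelly and Fefferman \cite{DF83} and Gromov \cite{Gro91}. For
the Laplacian on functions, the first variation in a K{\"a}hler class is
computed in \cite{AJK15}, and a comparison of this kind on Riemann
surfaces appears in \cite{Liu26}.

\begin{proof}
Put $\omega_t=\omega+t\,dd^c\varphi$ and $\lambda(t)=\lambda_1(\omega_t)$.
We have
\begin{equation}\label{rayleigh}
\lambda(t)=\inf_x\frac{\|dx\|_t^2}{\dist_t(x,\ker d)^2},
\end{equation}
where $x$ runs over the smooth forms which are not closed. As $\ker d$
does not depend on $t$, the function $\lambda$ is Lipschitz.

Fix $t$, and let $\Lambda$ be the contraction with $\omega_t$. By
diagonalizing $dd^c\varphi$ at each point, one finds that the scalar
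products vary according to
$$ \langle x,y\rangle_{t+s}=\langle(1+sP+O(s^2))x,y\rangle_t,\qquad
P=[\Lambda,dd^c\varphi\wedge\cdot\,], $$
where the remainder is bounded in operator norm.

Let $\mathscr{V}$ be the eigenspace of $\lambda=\lambda(t)$. By the
K{\"a}hler identities, it is preserved by $\omega_t\wedge\cdot$, $d$,
$d^c$ and their adjoints. On $\mathscr{V}$, the operators $d$ and $d^c$
have norm at most $\sqrt\lambda$. From the identity
$$ dd^c\varphi\wedge y
=dd^c(\varphi y)-d(\varphi\,d^cy)+d^c(\varphi\,dy)+\varphi\,dd^cy $$
we deduce that for $y,y'\in\mathscr{V}$
$$ |\langle dd^c\varphi\wedge y,y'\rangle|
\leq4\lambda\sup|\varphi|\,\|y\|\,\|y'\|. $$
Now
$\langle Py,y\rangle=\langle dd^c\varphi\wedge y,\omega_t\wedge y\rangle
-\langle dd^c\varphi\wedge\Lambda y,y\rangle$, and therefore
\begin{equation}\label{Psmall}
|\langle Py,y\rangle|\leq c\lambda\sup|\varphi|\,\|y\|^2
\qquad\textrm{for }y\in\mathscr{V}.
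\end{equation}

Choose a nonzero coexact form $x\in\mathscr{V}$. It realizes the infimum
(\ref{rayleigh}). For every closed form $y$, the Cauchy-Schwarz
inequality gives
$$ \|x\|_t^4=\langle x+y,x\rangle_t^2\leq
\|x+y\|_{t+s}^2\;\langle(1-sP+O(s^2))x,x\rangle_t . $$
This is a lower bound for $\dist_{t+s}(x,\ker d)$. Use $x$ as a test
form at time $t+s$, and apply (\ref{Psmall}) to $x$ and to $dx$:
$$ \lambda(t+s)\leq\lambda\big(1+2c\lambda\sup|\varphi|\,|s|+O(s^2)\big). $$
This holds for both signs of $s$. So wherever $\lambda$ is
differentiable we have $|\lambda'|\leq2c\lambda^2\sup|\varphi|$, and the
lemma follows by integration.
\end{proof}

\section{Proof of theorem \ref{th:crit}}\label{s_proof}

Let $N$ be the complex dimension of $M$, which we can suppose positive.

Blow up the closure of $M$ in $\bP^m$ along centres at infinity. We
obtain a smooth projective compactification $Y$, to which $\eta$
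extends, and whose boundary $Z=\bigcup Z_i$ has simple normal crossings.
A large multiple of the hyperplane at infinity, minus a combination of
the exceptional divisors, is an ample divisor $\sum a_iZ_i$ with all
$a_i>0$. By the Poincar{\'e}-Lelong formula, there is a function $\rho$
on $M$, comparable to $\ell$, such that $dd^c\rho$ extends to a
K{\"a}hler form on $Y$.

By (i) and (iii), we have
\begin{equation}\label{ellmax}
\ell\leq cR\sqrt L\quad\textrm{on the set }\{V_R\leq2R\}\supset B(R).
\end{equation}
So we can subtract a multiple of $\rho$ from $u$ without affecting the
hypotheses. We shall therefore suppose that $\eta$ is a K{\"a}hler form
on $Y$.

\subsubsection*{An auxiliary manifold}

We use a deformation to the normal cone of the boundary. Starting from
$Y\times\bP^1$, blow up $Z_1\times\{0\}$, then the copy of $Z_2$ in the
strict transform of $Y\times\{0\}$, and so on. This gives a smooth
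projective compactification $\hY$ of $M\times\bP^1$. The strict
transform $Y'$ of $Y\times\{0\}$ is disjoint from the strict transforms
$Z'_i$ of the divisors $Z_i\times\bP^1$. The fibre over $0\in\bP^1$ is
$Y'+E$, where the divisor $E$ lies at infinity. We identify $Y$ with the
fibre over $\infty$. Let $\sigma$ be the pullback of a K{\"a}hler form
of area $1$ on $\bP^1$, so that $[\sigma]=[Y']+[E]$.

\begin{lemma}\label{l_boundary}
If $x\in H^*(\hY)$ satisfies $[E]\cdot x=0$, then $x|_Y$ is in the image
of $H_c^*(M)$.
\end{lemma}
\begin{proof}
Since $Y'$ does not meet $Z'_i$, the classes $[\sigma]$ and $[E]$ have
the same restriction to $Z'_i$. Hence $[\sigma]\cdot x|_{Z'_i}=0$. The
direct image of this class by the projection $Z'_i\to Z_i$ is the
restriction of $x|_Y$ to $Z_i$, which therefore vanishes. By a theorem
of Deligne \cite[proposition 8.2.7]{Del74}, a class on $Y$ which
vanishes on every $Z_i$ vanishes on $Z$. It then comes from
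$H^*(Y,Z)=H^*_c(M)$.
\end{proof}

Subtract from $[\sigma]+\sum a_i[Z_i\times\bP^1]$ a suitable small
combination of the exceptional divisors. The result is a K{\"a}hler
class on $\hY$, which is the sum of $[\sigma]$ and of a divisor with
positive coefficients along all the components at infinity. It remains
so after adding $\epsilon[E]$, for $\epsilon>0$ small. We obtain two
K{\"a}hler forms $\Omega_0$ and $\Omega_1$ on $\hY$, and two functions
$\rho_0$ and $\rho_1$ on $M\times\bP^1$, with
\begin{equation}\label{Omega}
\Omega_j=\sigma+dd^c\rho_j,\qquad c^{-1}\ell\leq\rho_j\leq c\,\ell,\qquad
[\Omega_1]-[\Omega_0]=\epsilon[E].
\end{equation}

\subsubsection*{Closing up the balls}

\begin{lemma}\label{l_cap}
Let $s=c_2R\sqrt L$, where $c_2$ is a large constant. For $j=0,1$ there
are K{\"a}hler forms
$$ \omega_j=\eta+s\Omega_j+dd^c\varphi_j $$
on $\hY$, such that $\sup|\varphi_j|\leq cR^2L$, and
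$\omega_j=\omega+s\sigma$ on $B(R)\times\bP^1$.
\end{lemma}
\begin{proof}
Denote by $\rmax$ a regularized maximum, equal to the maximum when its
arguments differ by at least $1$. It preserves smooth strictly
$\eta$-plurisubharmonic functions \cite[I.5.18]{Dem}.

The function $c_1R(V_R-\frac32R)$ is continuous and strictly
$\eta$-plurisubharmonic. By Richberg's theorem \cite[I.5.21]{Dem}, it
differs by less than $1$ from a smooth function $v$ with the same
property. If $c_1$ is large, then by (i) and (ii)
$$ v<u-2\ \textrm{ on }B(R),\qquad
v>u+2\ \textrm{ on }\{\tfrac74R\leq V_R\leq2R\}. $$
Define $w=\rmax(u,v)$ on $\{V_R<2R\}$, and $w=v$ elsewhere. Then $w$ is
smooth, $\eta+dd^cw>0$ on $M$, and $w=u$ near $B(R)$. By (ii) and (iii),
$$ -cR^2\leq w\leq cR^2+cR\sqrt L\;\ell . $$

Now fix $c_2$ so large that $s\rho_j-w\geq\ell-cR^2$. By
(\ref{ellmax}), there is a constant $K=c_3R^2L$ such that
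$s\rho_j-K<w-2$ on $B(R)\times\bP^1$. Put
$$ w_j=\rmax(w,s\rho_j-K),\qquad \varphi_j=w_j-(s\rho_j-K). $$
The function $\varphi_j$ has compact support in $M\times\bP^1$, and
$0\leq\varphi_j\leq K+cR^2$. Both $w$ and $s\rho_j$ are strictly
$(\eta+s\sigma)$-plurisubharmonic. So the form
$\omega_j=\eta+s\sigma+dd^cw_j$ is positive on $M\times\bP^1$. It is
equal to $\omega+s\sigma$ on $B(R)\times\bP^1$, and to $\eta+s\Omega_j$
near infinity.
\end{proof}

From now on, norms on $\hY$ are taken for the K{\"a}hler metric
$$ \varpi=s\sigma+\frac12(\omega_0+\omega_1). $$
It has the following properties.
\begin{enumerate}
\item On $B(R)\times\bP^1$ it is the product metric $\omega+2s\sigma$,
and $|\sigma|\leq c/s$ everywhere.
\item The closed form $\Theta=\omega_1-\omega_0$ is bounded
independently of $R$, because $\omega_j\leq2\varpi$. It vanishes on
$B(R)\times\bP^1$, and its class is $s\epsilon[E]$.
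\item We have $\varpi=s\Omega+dd^c\varphi$ with $\sup|\varphi|\leq cR^2L$,
where $\Omega=\sigma+\frac12(\Omega_0+\Omega_1)+\eta/s$ converges to a
fixed K{\"a}hler form as $R\to\infty$.
\end{enumerate}
The last property has two consequences. First, by lemma \ref{l_eigen},
\begin{equation}\label{gap}
\frac1{\lambda_1(\varpi)}\leq cs+cR^2L\leq cR^2L .
\end{equation}
Second, by the Hodge-Riemann relations, the $L^2$ norm of the harmonic
representative of a class depends only on the K{\"a}hler class. So if
$|\cdot|$ is a fixed norm on $H^*(\hY)$, then for $x\in H^j(\hY)$ this
$L^2$ norm satisfies
\begin{equation}\label{hodge}
c^{-1}s^{(N+1-j)/2}|x|\leq\|x\|\leq c\,s^{(N+1-j)/2}|x| .
\end{equation}

\subsubsection*{The class of a harmonic form}

Let $\psi$ be a nonzero $L^2$ harmonic form of degree $j$ on $M$. Since
the metric is complete, $\psi$ and $\psi'=*\psi$ are closed and
coclosed. We must show that $\psi$ is not exact.

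Let $m(R)$ be the integral of $|\psi|^2$ on $B(R)-B(R/2)$. The series
$\sum_im(2^i)$ converges, and $\sum1/i$ diverges. Therefore there is a
sequence $R\to\infty$ along which
\begin{equation}\label{mass}
m(R)\log R\longrightarrow0.
\end{equation}
All limits below are taken along this sequence.

Let $\chi_R$ be a Lipschitz cut-off function, equal to $1$ on $B(R/2)$,
supported in $B(R)$, and such that $|d\chi_R|\leq c/R$. Let $\beta$ and
$\beta'$ be the pullbacks of $\chi_R\psi$ and $\chi_R\psi'$ to
$B(R)\times\bP^1$, extended by zero to $\hY$. By property 1,
$$ \|\beta\|^2\leq cs,\qquad \|(d+d^*)\beta\|^2\leq\frac{cs\,m(R)}{R^2}, $$
and similarly for $\beta'$. Let $\psi_R$ and $\psi'_R$ be the harmonic
projections of $\beta$ and $\beta'$ on $\hY$. From (\ref{gap}) and
(\ref{mass}) we deduce
\begin{equation}\label{approx}
\|\psi_R-\beta\|^2+\|\psi'_R-\beta'\|^2\leq cs\,m(R)\log R=o(s).
\end{equation}

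By (\ref{hodge}), the classes $s^{(N-j)/2}[\psi_R]$ and
$s^{(j-N)/2}[\psi'_R]$ are bounded. After extracting a subsequence, they
converge to classes $x\in H^j(\hY)$ and $x'\in H^{2N-j}(\hY)$. Since
$|\sigma|\leq c/s$, the estimate (\ref{approx}) gives
\begin{equation}\label{pairing}
\int_Yx\wedge x'=\lim\int_{\hY}\psi_R\wedge\psi'_R\wedge\sigma
=\lim\int_M\chi_R^2|\psi|^2=\|\psi\|^2\neq0 .
\end{equation}

Next we use the form $\Theta$. As $\Theta\wedge\beta=0$, we have
$$ \|\Theta\wedge\psi_R\|=\|\Theta\wedge(\psi_R-\beta)\|=o(\sqrt s). $$
This form is closed, and its class is $s\epsilon[E]\cdot[\psi_R]$.
Applying (\ref{hodge}) in degree $j+2$, we get
$$ \big|[E]\cdot[\psi_R]\big|=o\big(s^{(j-N)/2}\big), $$
that is $[E]\cdot x=0$. In the same way $[E]\cdot x'=0$. By lemma
\ref{l_boundary}, both $x|_Y$ and $x'|_Y$ come from $H^*_c(M)$.

These two classes are nonzero by (\ref{pairing}), and $H_c^*(M)$
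vanishes in degrees less than $N$ because $M$ is affine. Hence $j=N$.
Represent $x'|_Y$ by a closed form $b$ with compact support in $M$. For
$R$ large, the support of $b$ is contained in $B(R/2)$, and
$\|b\wedge\sigma\|\leq c/\sqrt s$. Using (\ref{approx}) once more,
$$ \|\psi\|^2=\int_Yx\wedge b=\lim\int_{\hY}\psi_R\wedge b\wedge\sigma
=\int_M\psi\wedge b . $$
So $\psi$ is not exact, and the map $\cH^*(M)\to H^*(M)$ is injective.

Finally, suppose that $\psi\in\cH^*(M)$ is orthogonal to the image of
$H_c^*(M)$ in (\ref{int-H}). Then $*\psi$ pairs to zero with every
closed form with compact support. So $*\psi$ is exact, and vanishes by
what we have just proven. As $H_c^*(M)$ is finite dimensional, it
therefore maps onto $\cH^*(M)$, and the two spaces have the same image
in $H^*(M)$.\qed

\end{document}
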